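\documentclass[leqno,11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rmks}{Remarks}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\gcal}{\mathcal{G}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\qcal}{\mathcal{Q}}
\newcommand{\ucal}{\mathcal{U}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Sums of Four Smooth Squares}
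\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

Lagrange proved in 1770 that every positive integer $N$ is a sum of four squares, and Jacobi later counted the representations. The set
\[
\scal=\scal(N)=\{x\in\Z^4 : x_1^2+x_2^2+x_3^2+x_4^2=N\}
\]
has exactly
\begin{equation}\label{jacobi}
|\scal|=8\sum_{d\mid N,\ 4\nmid d}d
\end{equation}
elements. If $8\mid N$ then all the coordinates are even, so nothing is lost by supposing that $8\nmid N$. In that case there are at least $N$ representations, and one expects their four coordinates to factor much as four independent random integers of size $\sqrt N$ would.

For a long time the evidence for this came from Kloosterman's form of the circle method, combined with sieves. Plaksin \cite{Pl} counted the representations in which two coordinates are prime and the other two are unrestricted. Br\"udern and Fouvry \cite{BF} made all four coordinates almost-prime. At the opposite extreme, Blomer, Br\"udern and Dietmann \cite{BBD} studied the representations in which no coordinate has a prime factor greater than $N^{\theta/2}$. They obtained a lower bound of the expected order for $\theta>e^{-1/3}=0.716\ldots$, and the existence of such representations for $\theta>365/592=0.616\ldots$. We know of no smaller exponents in the literature.

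Very recently Green and Peluse \cite{GP} showed that every large $N\equiv4\pmod{24}$ is a sum of four squares of primes; they report a related proof by Ding, Li, Liu, Sun and Zhao. The argument of \cite{GP}, which has an antecedent in the work of Green and Sawhney \cite{GS}, brings in the Gowers norms. It is confined to representations in which $x_1^2+x_2^2$ and $x_3^2+x_4^2$ have abnormally many prime factors. As its authors point out, it therefore gives neither an asymptotic formula nor a lower bound of the right order.

In this paper we work with the whole of $\scal$. We settle the problem of smooth squares for every $\theta>0$, with an asymptotic formula. Let $P^+(n)$ be the largest prime factor of $n$, with $P^+(0)=P^+(\pm1)=1$, and let $\rho$ be Dickman's function.

\begin{thm}[Smooth Squares Theorem]\label{SST}
Fix $\theta_1,\dots,\theta_4\in(0,1]$. As $N\to\infty$ with $8\nmid N$ we have
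\begin{equation}\label{sst}
\bigl|\{x\in\scal : P^+(x_j)\le N^{\theta_j/2}\text{ for }1\le j\le4\}\bigr|
\sim |\scal|\prod_{j=1}^4\rho(1/\theta_j).
\end{equation}
\end{thm}

\begin{cor}\label{cor}
Let $\eps>0$. Every sufficiently large integer $N$ can be written as $x_1^2+x_2^2+x_3^2+x_4^2$ with $P^+(x_j)\le N^\eps$ for all $j$. If $8\nmid N$, the $x_j$ can be taken positive.
\end{cor}

We also obtain the analogue of Chowla's conjecture on each individual sphere. Let $\lambda$ be Liouville's function, with $\lambda(-n)=\lambda(n)$ and $\lambda(0)=0$.

\begin{thm}[Parity Theorem]\label{PT}
As $N\to\infty$ with $8\nmid N$, each of the sixteen patterns of signs is taken by $(\lambda(x_1),\dots,\lambda(x_4))$ at $(\frac1{16}+o(1))|\scal|$ points of $\scal$. In particular
\[
\sum_{x_1^2+x_2^2+x_3^2+x_4^2=N}\lambda(x_1x_2x_3x_4)=o(|\scal|).
\]
\end{thm}

Both theorems come from a statement about general multiplicative functions. Throughout, $P=\lfloor\sqrt N\rfloor$, and a function is called \emph{$1$-bounded} if its modulus is at most $1$.

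\begin{thm}[Independence Theorem]\label{IT}
Let $N\to\infty$ through any sequence of integers not divisible by $8$. Let $f$ be a $1$-bounded multiplicative function and let $|L|\le1$; both may depend on $N$. Suppose that for every fixed $a$ and $Q\ge1$
\begin{equation}\label{even}
\max_{t\le P}\Bigl|\sum_{\substack{1\le n\le t\\ n\equiv a\ (Q)}}(f(n)-L)\Bigr|=o(P).
\end{equation}
Put $f(0)=0$. Then, uniformly for $1$-bounded $g:\Z\to\C$ and $\Phi:\Z^2\to\C$,
\[
\sum_{x\in\scal}f(|x_1|)g(x_2)\Phi(x_3,x_4)=L\sum_{x\in\scal}g(x_2)\Phi(x_3,x_4)+o(|\scal|).
\]
\end{thm}

Multiplicativity is needed only to estimate a Gowers norm. For $f:\Z\to\C$ supported in $[-P,P]$ we define
\begin{equation}\label{norm}
\|f\|^8=P^{-4}\sum_{n\in\Z}\ \sum_{h\in\Z^3}\ \prod_{\omega\in\{0,1\}^3}\mathcal C^{|\omega|}f(n+\omega\cdot h),
\end{equation}
where $\mathcal C$ is complex conjugation. This is a norm, and it is unchanged when $f$ is multiplied by an additive character. Most of the paper is occupied with the following result.

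\begin{thm}[Main Theorem]\label{MT}
For every $\eps>0$ there are $\delta>0$ and $N_0$ with the following property. Let $N\ge N_0$, $8\nmid N$. Let $f,g$ be $1$-bounded functions supported in $[-P,P]$, and let $\Phi:\Z^2\to\C$ be $1$-bounded. If $\|f\|\le\delta$, then
\begin{equation}\label{mt}
\Bigl|\sum_{x\in\scal}f(x_1)g(x_2)\Phi(x_3,x_4)\Bigr|\le\eps|\scal|.
\end{equation}
\end{thm}

\begin{rmks}
The $U^3$ norm \eqref{norm} cannot be replaced by the $U^2$ norm. Indeed, if every coordinate is given the weight $e^{2\pi i\sqrt2x^2}$, the product of the weights is constant on $\scal$.

The boundedness of the weights is essential to our proof. The asymptotic formula for four squares of primes is not reached here, and we make no claim when the $\theta_j$ tend to zero at a prescribed rate.
\end{rmks}

Let us describe the proof. Put $z=x_1+ix_2$. After summation over $x_3,x_4$ the sum in \eqref{mt} becomes the correlation of $f(\re z)g(\im z)$ with a function of $|z|$. That function is not affected when a Gaussian prime factor of $z$ is replaced by its conjugate. Averaging over such replacements and applying Cauchy's inequality, one meets four linear forms in two variables, and these are controlled by $\|f\|$. This device is the one used in \cite{GP}.

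The difficulty lies in the weight $r(N-|z|^2)$ which $z$ carries, where $r(m)$ is the number of representations of $m$ as a sum of two squares. If Cauchy's inequality is used to remove this weight, it costs a power of $\log N$. In \cite{GP} the loss is recovered by prescribing a multiple of $\log\log N$ prime factors of $z$, and by using a very strong bound for the Gowers norm. Neither remedy is available for a typical point of $\scal$ and a general multiplicative function. We shall instead keep the weight inside Cauchy's inequality, so that only a constant is lost. Then the small prime factors which a typical $z$ already has are enough.

To make this possible we replace $r$ by a short divisor sum of the same average size (Sections 2--4), and show that the new weight does not correlate with functions of linear forms (Sections 5, 6). The strategy is that of Green and Tao \cite{GT}. Majorants of this kind for $r$ were constructed by Matthiesen \cite{Ma}, and correlations of sieve weights at polynomial arguments were treated by Tao and Ziegler \cite{TZ}. The Main Theorem is proved in Sections 7--10, and the other results are derived from it in Sections 11, 12.

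We write $\E$ for an average over a finite set, $\tau$ for the divisor function and $\chi$ for the non-principal character modulo $4$. The letters $p$ and $\ell$ denote primes. Implied constants are absolute unless the contrary is indicated, and $N$ is always large in terms of the other parameters.

\section{Congruences on the disc}

Put
\[
m(z)=N-|z|^2,\qquad \dcal=\{z\in\Z[i] : |z|^2<N\},\qquad \fs=\prod_{p\mid N}\Bigl(1+\frac1p\Bigr).
\]
Since $8\nmid N$, formula \eqref{jacobi} gives
\begin{equation}\label{lower}
|\scal|\ge N\fs.
\end{equation}
The factor $\fs\ll\log N$ is unbounded, so our upper bounds will have to contain it to the first power exactly.

Let $\gamma(d)$ be the proportion of the classes $z\in\Z[i]/d\Z[i]$ for which $d\mid m(z)$. This is a multiplicative function. The Gauss sum $G(a,d)=\sum_{x\,(d)}e^{2\pi iax^2/d}$ satisfies $|G(a,d)|^2\le2d\,(a,d)$, and therefore
\begin{equation}\label{gamma}
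\gamma(d)\le d^{-3}\sum_{a\,(d)}|G(a,d)|^2\le 2\tau(d)/d.
\end{equation}
We have $\gamma(2)=\frac12$, and for odd $p$
\[
\gamma(p)=\frac1p-\frac{\chi(p)}{p^2}\quad\text{if }p\nmid N,\qquad
\gamma(p)=\frac{1+\chi(p)}p-\frac{\chi(p)}{p^2}\quad\text{if }p\mid N.
\]
In particular $\gamma(p)\le\min(\frac2p,\frac12)$. The series $\sum\chi(p)/p$ converges, so uniformly in $y_1,y_2$ we have
\begin{equation}\label{chigamma}
\exp\Bigl(\sum_{y_1<p\le y_2}\chi(p)\gamma(p)\Bigr)\ll\fs.
\end{equation}
If $d\le\sqrt N$, each class modulo $d$ contains $\pi Nd^{-2}+O(\sqrt N/d)$ points of $\dcal$. Hence, by \eqref{gamma},
\begin{equation}\label{count}
|\{z\in\dcal : d\mid m(z)\}|=\pi N\gamma(d)+O(\tau(d)\sqrt N).
\end{equation}

\section{An upper bound on the sphere}

Let $Y=N^{1/20}$. We call $m\in[1,N]$ \emph{exceptional} if it has a divisor $a>\sqrt Y$ of one of two kinds: either $a=\ell^j$ with $j\ge2$, or $P^+(a)\le(\log N)^2$. The sum of $1/a$ over the numbers of the first kind is $O(Y^{-1/4})$. Over those of the second kind it is at most
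\[
Y^{-1/6}\prod_{\ell\le(\log N)^2}(1-\ell^{-2/3})^{-1}=Y^{-1/6}N^{o(1)}.
\]
Let $\dcal^*$ be the set of $z\in\dcal$ for which $m(z)$ is not exceptional. Since $r(m)r(N-m)\le N^{o(1)}$ for $0\le m\le N$, we obtain
\begin{equation}\label{exc}
\sum_{|z|^2\le N,\ z\notin\dcal^*}r(m(z))\ll N^{1-1/200}.
\end{equation}
The next lemma is proved by the method of Erd\H os and Shiu \cite{Sh}. We give the details because the dependence on $\fs$ matters.

\begin{lem}\label{shiu}
For every prime power $q=p^j\le Y$ with $j\ge1$ we have
\[
\sum_{z\in\dcal^*,\ q\,\|\,m(z)}r(m(z))\ll\frac{(j+1)^2}{q}N\fs.
\]
\end{lem}

\begin{proof}
The function $r_0=r/4=1*\chi$ is multiplicative, and $0\le r_0\le\tau$. Arrange the exact prime power divisors of $m(z)/q$ in increasing order of the primes, and let $a$ be the longest initial product which does not exceed $Y$. Thus $m(z)=qab$ with $q,a,b$ coprime in pairs.

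We attach an integer $k\ge1$ to $z$. If $b$ has no prime factor up to $\sqrt Y$, put $k=1$. Otherwise the least prime factor $\ell$ of $b$ satisfies $Y^{1/(k+1)}<\ell\le Y^{1/k}$ for a unique $k\ge2$. In the latter case the exact power of $\ell$ in $b$ is at most $\sqrt Y$, because $m(z)$ is not exceptional. The maximality of $a$ then gives $a>\sqrt Y$, and consequently $Y^{1/k}>P^+(a)>(\log N)^2$.

In both cases, writing $y=Y^{1/k}$, we have $y>(\log N)^2$ and $P^+(a)\le y$, and every prime factor of $b$ exceeds $Y^{1/(k+1)}$. So $b$ has at most $20(k+1)$ prime factors counted with multiplicity, and
\begin{equation}\label{rb}
r(m(z))\ll(j+1)\,2^{20k}\,r_0(a).
\end{equation}

Fix $k$ and $a$. We count the $z\in\dcal$ with $qa\mid m(z)$ for which $m(z)$ has no prime factor $\ell\le Y^{1/(k+1)}$ with $\ell\nmid qa$. By \eqref{count} and Selberg's upper bound sieve \cite[Theorem 4.1]{HR}, their number is
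\begin{align*}
&\ll N\gamma(qa)\prod_{\ell\le Y^{1/(k+1)},\ \ell\nmid qa}(1-\gamma(\ell))+\sqrt N\sum_{d\le Y}\tau(d)^2\tau(qad)\\
&\ll N\gamma(q)\gamma(a)\prod_{\ell\mid a}(1-\gamma(\ell))^{-1}\exp\Bigl(-\sum_{\ell\le y}\gamma(\ell)\Bigr)+YN^{1/2+o(1)}.
\end{align*}
As $k\ll\log N/\log\log N$, we have $2^{20k}=N^{o(1)}$. Hence the last term, multiplied by \eqref{rb} and summed over $a\le Y$ and over $k$, contributes $O(N^{2/3})$, which is $O(N/q)$.

For the first term put $\sigma=40/\log y\le\frac14$. We have $1\ll e^{-20k}a^\sigma$: this is trivial if $k=1$, and it follows from $a>\sqrt Y$ if $k\ge2$. Therefore
\begin{align*}
\sum_a r_0(a)\gamma(a)\prod_{\ell\mid a}(1-\gamma(\ell))^{-1}
&\ll e^{-20k}\prod_{\ell\le y}\Bigl(1+\sum_{n\ge1}\frac{r_0(\ell^n)\gamma(\ell^n)\ell^{n\sigma}}{1-\gamma(\ell)}\Bigr)\\
&\ll e^{-20k}\exp\Bigl(\sum_{\ell\le y}r_0(\ell)\gamma(\ell)\Bigr).
\end{align*}
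Here we used $\ell^\sigma=1+O(\log\ell/\log y)$, and the fact that by \eqref{gamma} the terms with $n\ge2$ sum to $O(\ell^{-3/2})$. Now $r_0(\ell)-1=\chi(\ell)$, so by \eqref{chigamma} the total contribution is
\[
\ll(j+1)\gamma(q)N\fs\sum_{k\ge1}(2/e)^{20k}.
\]
One more application of \eqref{gamma} finishes the proof.
\end{proof}

\section{A majorant for $r(m)$}

Put $R=N^{1/300}$. Fix a smooth function $\psi:\R\to[0,1]$ which is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Given $B\ge2$, let $\beta$ be the multiplicative function, supported on squarefree numbers, with
\[
\beta(p)=\begin{cases}
0&\text{if }p\le B,\\
\sqrt2-1&\text{if }p>B,\ p\equiv1\pmod4,\\
-1&\text{if }p>B,\ p\equiv3\pmod4.
\end{cases}
\]
The values are chosen so that
\begin{equation}\label{beta}
(1+\beta(p))^2=1+\chi(p)\qquad\text{for }p>B.
\end{equation}
For every $m\in\Z$, positive or not, we define
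\begin{equation}\label{nu}
\nu(m)=\Bigl(\sum_{d\mid m}\beta(d)\,\psi\Bigl(\frac{\log d}{\log R}\Bigr)\Bigr)^2.
\end{equation}

\begin{prop}\label{major}
For every $\eps>0$ there are $B\ge2$ and $C\ge1$, depending only on $\eps$, and for large $N$ a set $\gcal\subset\dcal$, such that
\[
r(m(z))\le C\nu(m(z))\quad\text{for }z\in\gcal,\qquad\qquad
\sum_{|z|^2\le N,\ z\notin\gcal}r(m(z))\le\frac\eps2N\fs.
\]
\end{prop}

\begin{proof}
We obtain $\gcal$ by deleting two sets from $\dcal^*$. First delete the $z$ for which $p^j\,\|\,m(z)$ for some $p^j>B$ with $j\ge2$. Such a prime power is at most $\sqrt Y$. By Lemma \ref{shiu} these points contribute
\[
\ll N\fs\sum_{p^j>B,\ j\ge2}(j+1)^2p^{-j}.
\]
This is the tail of a convergent series, so for a suitable $B$ the contribution is at most $\eps N\fs/6$. For the points which remain, no prime $p>B$ divides $m(z)$ more than once.

Next let $0<\eta<1$, and let $m_1$ be the product of the primes in $(B,R^\eta]$ which divide $m(z)$. Delete the $z$ for which $m_1>\sqrt R$. Using Lemma \ref{shiu} again, we find that they contribute at most
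\[
\frac2{\log R}\sum_{p\le R^\eta}\log p\sum_{z\in\dcal^*,\ p\,\|\,m(z)}r(m(z))\ll\eta N\fs.
\]
For a suitable $\eta$ this too is at most $\eps N\fs/6$. Together with \eqref{exc} this proves the second assertion.

Now let $z\in\gcal$ and $r(m(z))\ne0$. Write $m(z)=m_0m_1m_2$, where $m_0$ is composed of primes up to $B$ and $m_2$ of primes greater than $R^\eta$. Then $m_0\le B^B$, and $m_2$ has at most $300/\eta$ prime factors. Hence $r(m(z))\le Cr_0(m_1)$ with $C=C(B,\eta)$. Every prime factor $p>B$ of $m(z)$ occurs to the first power, so it is $\equiv1\pmod4$. Thus all the terms of the sum in \eqref{nu} are non-negative. We keep only those with $d\mid m_1$, for which $\psi=1$, and obtain $\nu(m(z))\ge r_0(m_1)$ from \eqref{beta}.
\end{proof}

\section{The majorant in residue classes}

Let $w\ge\max(B,100)$ and put
\[
W=\prod_{p\le w}p^2.
\]
We let $c$ run over the $W^2$ Gaussian integers with $0\le\re c,\ \im c<W$. For $z\in\Z[i]$ define
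\begin{equation}\label{Pz}
\pcal(z)=\{p\le w : p\equiv1\ (\mathrm{mod}\ 4),\ \ p\text{ divides }|z|^2\text{ exactly once}\}.
\end{equation}
This set is determined by $|z|^2$, and also by the class of $z$ modulo $W$.

As in \cite[Appendix D]{GT} we write $e^x\psi(x)=\int_\R\xi(t)e^{-ixt}\,dt$, where $\xi$ is a Schwartz function. Then
\begin{equation}\label{fourier}
\psi\Bigl(\frac{\log d}{\log R}\Bigr)=\int_\R\xi(t)d^{-s}\,dt,\qquad s=\frac{1+it}{\log R}.
\end{equation}
Let $s'$ correspond to $t'$ in the same way. Define $\kappa_p=\kappa_p(t,t')$ by
\[
1+\kappa_p=(1+\beta(p)p^{-s})(1+\beta(p)p^{-s'}),
\]
so that $|\kappa_p|\le3p^{-1/\log R}$. Put
\[
Z_c(t,t')=\prod_{p\le w,\ p\mid m(c)}(1+\kappa_p)\prod_{p>w}(1+\kappa_p\gamma(p)),
\]
\begin{equation}\label{MK}
M_c=\iint\xi(t)\xi(t')Z_c(t,t')\,dt\,dt',\qquad K_c=\iint|\xi(t)\xi(t')Z_c(t,t')|\,dt\,dt'.
\end{equation}
Opening the square in \eqref{nu} and inserting \eqref{fourier}, we see that $M_c$ is the mean value of the periodic function $u\mapsto\nu(m(c+Wu))$ on $\Z[i]$. In particular $0\le M_c\le K_c$. There will be no need to evaluate $M_c$.

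\begin{lem}\label{means}
We have
\begin{align}
W^{-2}\sum_cK_c&\ll\fs,\label{K1}\\
W^{-2}\sum_c2^{-|\pcal(c)|}K_c&\ll\fs\,(\log w)^{-1/24}.\label{K2}
\end{align}
\end{lem}

\begin{proof}
Fix $t,t'$, and put $T=2+|t|+|t'|$ and
\[
A_p=1-\gamma(p)+\gamma(p)|1+\kappa_p|.
\]
We have $|1+\kappa_p\gamma(p)|\le A_p$, so the Chinese remainder theorem gives
\[
W^{-2}\sum_c|Z_c(t,t')|\le\prod_pA_p\le\exp\Bigl(\sum_p(|1+\kappa_p|-1)\gamma(p)\Bigr).
\]
The primes $p\le B$ contribute nothing to the last sum. For $B<p\le R^{1/T}$ it follows from \eqref{beta} that
\[
|1+\kappa_p|-1=\chi(p)+O(T\log p/\log R).
\]
By \eqref{chigamma} these primes contribute at most $\log\fs+O(1)$. The remaining primes contribute at most
\[
6\sum_{p>R^{1/T}}p^{-1-1/\log R}\le6\log T+O(1).
\]
Thus $\prod_pA_p\ll T^6\fs$, and integration gives \eqref{K1}.

The insertion of $2^{-|\pcal(c)|}$ alters only the factors $A_p$ with $p\le w$, $p\equiv1\pmod4$. Such an $A_p$ is the average over $c$ modulo $p^2$ of a weight which equals $|1+\kappa_p|$ if $p\mid m(c)$, and $1$ otherwise. This weight lies in $[\frac13,2]$, because $0\le\beta(p)\le\sqrt2-1$. It is now halved when $p$ divides $|c|^2$ exactly once, which happens for a proportion $2p^{-1}(1-p^{-1})^2\ge p^{-1}$ of the classes. So $A_p$ is replaced by a number not exceeding
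\[
A_p-\frac1{6p}\le A_p\Bigl(1-\frac1{12p}\Bigr).
\]
The product of $1-1/(12p)$ over these primes is $O((\log w)^{-1/24})$, and \eqref{K2} follows.
\end{proof}

\section{Correlations of the majorant}

Fix $c$ and consider the real function
\[
\phi(u)=\nu(m(c+Wu))-M_c,\qquad u\in\Z[i].
\]
We shall show that $\phi$ has little correlation with a product of four bounded functions, each of which is invariant in some direction.

\begin{prop}\label{remove}
Let $v_1,\dots,v_4$ be non-zero Gaussian integers with $|v_j|\le W$, whose norms have no prime factor greater than $w$. Let $F_1,\dots,F_4$ be $1$-bounded functions on $\Z[i]$ with $F_j(u+v_j)=F_j(u)$. Suppose that their product is supported in the square $|\re u|,|\im u|\le P/W+1$. Then
\[
\sum_u\phi(u)F_1(u)F_2(u)F_3(u)F_4(u)\ll NW^{-2}\bigl(K_cw^{-1/16}+N^{-1/200}\bigr).
\]
\end{prop}

We use the box inequality, which results from $k$ applications of Cauchy's inequality; see \cite[Appendix B]{GT}. Let $X$ be a finite set and let $\Psi,b_1,\dots,b_k$ be functions on $X^k$, where $b_j$ is $1$-bounded and independent of the $j$-th variable. Then
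\begin{equation}\label{box}
\Bigl|\E_{h\in X^k}\Psi(h)b_1(h)\cdots b_k(h)\Bigr|^{2^k}\le\E_{h^0,h^1\in X^k}\ \prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\Psi(h^\omega),
\end{equation}
where $h^\omega=(h_1^{\omega_1},\dots,h_k^{\omega_k})$ and the superscripts are indices.

\begin{proof}[Proof of Proposition \ref{remove}]
Let $H=\lfloor N^{1/3}\rfloor$ and $X=\{1,\dots,H\}$. Let $\ucal$ be the set of $u\in\Z[i]$ with $|\re u|,|\im u|\le2P/W$. For each $h\in X^4$ the sum in question is unchanged if we replace $u$ by $u+h\cdot v$, where $h\cdot v=\sum h_jv_j$, and sum over $u\in\ucal$. Moreover $F_j(u+h\cdot v)$ is independent of $h_j$. We average over $h$, apply \eqref{box} for each $u$, and then use H\"older's inequality. This bounds the sum by $|\ucal|J^{1/16}$, where
\[
J=\E_{u\in\ucal}\ \E_{h^0,h^1\in X^4}\ \prod_{\omega\in\{0,1\}^4}\phi(u+h^\omega\cdot v).
\]
It therefore suffices to prove that
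\begin{equation}\label{J}
J\ll K_c^{16}w^{-1}+N^{-1/11}.
\end{equation}
Put $m_\omega=m(c+W(u+h^\omega\cdot v))$. Multiplying out, we have
\begin{equation}\label{JO}
J=\sum_{\Omega\subset\{0,1\}^4}(-M_c)^{16-|\Omega|}J_\Omega,\qquad J_\Omega=\E_{u,h^0,h^1}\ \prod_{\omega\in\Omega}\nu(m_\omega).
\end{equation}

By \eqref{nu} the product in $J_\Omega$ is a sum of at most $R^{32}$ terms. Each term is a coefficient of modulus at most $1$, times the indicator of a system of congruences $[d_\omega,d'_\omega]\mid m_\omega$, $\omega\in\Omega$. The system involves ten integer variables and has period at most $R^{32}$ in each. Every variable runs over at least $H$ consecutive integers. So, with a total error $O(R^{64}/H)=O(N^{-1/10})$, we may replace the proportion of solutions of each system by its density over a complete period. These densities factor over the primes. Inserting \eqref{fourier}, we obtain
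\begin{equation}\label{JE}
J_\Omega=\idotsint\prod_pE_p\ \prod_{\omega\in\Omega}\xi(t_\omega)\xi(t'_\omega)\,dt_\omega\,dt'_\omega+O(N^{-1/10}),
\end{equation}
where
\[
E_p=\E_{u,h^0,h^1\ (\mathrm{mod}\ p)}\ \prod_{\omega\in\Omega}\bigl(1+\kappa_p(t_\omega,t'_\omega)\mathbf 1_{p\mid m_\omega}\bigr).
\]
The interchange of summation and integration is justified by absolute convergence, since $\re s>0$ and, for $p>w$, the event $p\mid m_\omega$ has probability $\gamma(p)\le2/p$.

If $p\le w$ then $m_\omega\equiv m(c)\pmod p$ for all $\omega$. So $E_p$ is exactly the product over $\omega\in\Omega$ of the factors at $p$ of $Z_c(t_\omega,t'_\omega)$.

Let $p>w$ and $\omega\ne\omega'$. Choose $j$ with $\omega_j\ne\omega'_j$. The variable $h_j^{\omega'_j}$ does not occur in $m_\omega$. On the other hand $m_{\omega'}$ is a quadratic polynomial in this variable, and its leading coefficient $-W^2|v_j|^2$ is prime to $p$. Hence $p$ divides both $m_\omega$ and $m_{\omega'}$ with probability at most $2\gamma(p)/p\le4/p^2$. It follows that
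\begin{align*}
E_p&=1+\gamma(p)\sum_{\omega\in\Omega}\kappa_p(t_\omega,t'_\omega)+O(p^{-2})\\
&=\bigl(1+O(p^{-2})\bigr)\prod_{\omega\in\Omega}\bigl(1+\kappa_p(t_\omega,t'_\omega)\gamma(p)\bigr).
\end{align*}
This holds whether or not $p$ divides $N$. Multiplying over all primes, we get
\[
\prod_pE_p=\bigl(1+O(w^{-1})\bigr)\prod_{\omega\in\Omega}Z_c(t_\omega,t'_\omega).
\]
Thus \eqref{JE} and \eqref{MK} give
\[
J_\Omega=M_c^{|\Omega|}+O\bigl(K_c^{|\Omega|}w^{-1}+N^{-1/10}\bigr).
\]
On substitution in \eqref{JO} the main terms add up to $(M_c-M_c)^{16}=0$. By \eqref{K1} we have $M_c\le K_c\ll W^2\log N$, so the error terms satisfy \eqref{J}.
\end{proof}

\section{Conjugation of Gaussian prime factors}

We begin the proof of the Main Theorem. Given $\eps$, take $B$, $C$ and $\gcal$ from Proposition \ref{major}. The sum to be estimated is
\[
\Sigma=\sum_{|z|^2\le N}F(z)b(z),
\]
where
\[
F(z)=f(\re z)g(\im z),\qquad b(z)=\sum_{x_3^2+x_4^2=m(z)}\Phi(x_3,x_4).
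\]
The function $F$ is supported in the square $\qcal$ given by $|\re z|,|\im z|\le P$, which contains $\dcal$. The function $b(z)$ depends only on $|z|$, and $|b(z)|\le r(m(z))$.

For every $p\le w$ with $p\equiv1\pmod4$ fix a factorization $p=\pi_p\overline\pi_p$. If $p\in\pcal(z)$, then exactly one of $\pi_p$, $\overline\pi_p$ divides $z$. For $I\subset\pcal(z)$ let $\alpha$ be the product of these divisors over $p\in I$, and put
\begin{equation}\label{zI}
z_I=z\,\overline\alpha/\alpha.
\end{equation}
For a given $I$, the number $\alpha$ depends only on the class of $z$ modulo $W$. We have $|z_I|=|z|$, so $\pcal(z_I)=\pcal(z)$. Also $(z_I)_{I'}=z_{I\triangle I'}$. Thus the subsets of $\pcal(z)$ form a group acting on the lattice points of the circle through $z$. Define
\[
A(z)=2^{-|\pcal(z)|}\sum_{I\subset\pcal(z)}F(z_I).
\]
This function is $1$-bounded and has finite support. On each circle, $A$ is the orthogonal projection of $F$ onto the invariant functions. Hence for every $n$
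\begin{equation}\label{proj}
\sum_{|z|^2=n}F(z)=\sum_{|z|^2=n}A(z),\qquad\sum_{|z|^2=n}|A(z)|^2=\sum_{|z|^2=n}F(z)\overline{A(z)}.
\end{equation}

By the first identity we may replace $F$ by $A$ in $\Sigma$. Proposition \ref{major} and Cauchy's inequality then give
\begin{equation}\label{cauchy}
|\Sigma|\le\frac\eps2N\fs+C\sum_{z\in\dcal}\nu(m(z))|A(z)|\le\frac\eps2N\fs+C(V_0V)^{1/2},
\end{equation}
where
\[
V_0=\sum_{z\in\qcal}\nu(m(z)),\qquad V=\sum_{z\in\Z[i]}\nu(m(z))|A(z)|^2.
\]
Here the ranges have been extended by positivity. We apply the second identity in \eqref{proj} and split into classes modulo $W$. This gives
\begin{equation}\label{V}
V=\sum_c2^{-|\pcal(c)|}\sum_{I\subset\pcal(c)}S(c,I),
\end{equation}
with
\[
S(c,I)=\sum_{z\equiv c\ (W)}\nu(m(z))F(z)\overline{F(z_I)}.
\]

\section{The diagonal contribution}

Write $z=c+Wu$. We apply Proposition \ref{remove} with $F_1$ and $F_2$ the indicators of the conditions $|\re z|\le P$ and $|\im z|\le P$, with $F_3=F_4=1$, and with $v_1=i$, $v_2=v_3=v_4=1$. Since $M_c\le K_c$, we get
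\begin{equation}\label{class}
\sum_{z\in\qcal,\ z\equiv c\ (W)}\nu(m(z))\ll NW^{-2}\bigl(K_c+N^{-1/200}\bigr).
\end{equation}
Summing over $c$ by means of \eqref{K1}, we find that
\begin{equation}\label{V0}
V_0\ll N\fs.
\end{equation}
The left side of \eqref{class} is also a bound for $S(c,\emptyset)$. By \eqref{K2}, the terms of \eqref{V} with $I=\emptyset$ therefore contribute
\begin{equation}\label{diag}
\ll N\fs\bigl((\log w)^{-1/24}+N^{-1/200}\bigr).
\end{equation}

\section{The off-diagonal contribution}

Fix $c$ and a non-empty $I\subset\pcal(c)$. The number $\alpha$ in \eqref{zI} is the same for all $z=c+Wu$. It is not a unit, it is coprime to $\overline\alpha$, and its norm $a=|\alpha|^2$ divides $W$. Since $\alpha^2\ne\pm\overline\alpha^2$, we have
\begin{equation}\label{nonzero}
0<|\re\alpha^2|\le W,\qquad0<|\im\alpha^2|\le W.
\end{equation}
Adding $\alpha^2$ to $u$ adds the real number $Wa$ to $z_I$. Therefore the four functions
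\[
f(\re z),\qquad g(\im z),\qquad\overline{f(\re z_I)},\qquad\overline{g(\im z_I)}
\]
of $u$ are invariant under translation by
\[
v_1=i,\qquad v_2=1,\qquad v_3=i\alpha^2,\qquad v_4=\alpha^2,
\]
respectively. Proposition \ref{remove} applies, and it gives
\begin{equation}\label{S}
S(c,I)=M_cS_0+O\bigl(NW^{-2}(K_cw^{-1/16}+N^{-1/200})\bigr),
\end{equation}
where
\[
S_0=\sum_{z\equiv c\ (W)}F(z)\overline{F(z_I)}.
\]
The weight has now disappeared. What is left is an instance of the generalized von Neumann inequality.

\begin{lem}\label{neumann}
We have $S_0\ll W^2N\|f\|$.
\end{lem}

\begin{proof}
Let $f_1$ be the restriction of $f$ to the class of $\re c$ modulo $W$, and let $f_2$ be the restriction of $g$ to the class of $\im c$. Detecting the first congruence by additive characters, we see that $\|f_1\|\le\|f\|$. Put $f_3(n)=\overline{f(n/a)}$ and $f_4(n)=\overline{g(n/a)}$ if $a\mid n$, and $f_3(n)=f_4(n)=0$ otherwise. Since $az_I=\overline\alpha^2z$, we have
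\[
S_0=\sum_{z\in\Z[i]}f_1(\re z)f_2(\im z)f_3(\re\overline\alpha^2z)f_4(\im\overline\alpha^2z).
\]
Choose a prime $q$ with $10WP<q\le20WP$. Every $f_j$ is supported in $[-WP,WP]$, and for $z\in\qcal$ all four arguments lie in $[-2WP,2WP]$. So the sum is unchanged if we regard the $f_j$ as functions on $\Z/q\Z$ and let $z$ run modulo $q$.

Replace $z$ by $z+h_2v_2+h_3v_3+h_4v_4$ and average over $h_2,h_3,h_4$ modulo $q$. For $j=2,3,4$ the factor $f_j$ is independent of $h_j$. In the argument of $f_1$ the coefficients of $h_2,h_3,h_4$ are $1$, $-\im\alpha^2$, $\re\alpha^2$, and by \eqref{nonzero} these are invertible modulo $q$. Hence \eqref{box} with $k=3$ and H\"older's inequality give
\[
|S_0|\le q^2\|f_1\|_{U^3(\Z/q\Z)}.
\]
The norm on the right is defined as in \eqref{norm}, but by an average over $n$ and $h$ modulo $q$. As $f_1$ is supported in $[-P,P]$ and $q>10P$, it equals $(P/q)^{1/2}\|f_1\|\le\|f\|$.
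\end{proof}

By \eqref{S}, Lemma \ref{neumann} and \eqref{K1}, the terms of \eqref{V} with $I\ne\emptyset$ contribute
\begin{equation}\label{off}
\ll N\fs\bigl(W^4\|f\|+w^{-1/16}+N^{-1/200}\bigr).
\end{equation}

\section{Proof of the Main Theorem completed}

We insert \eqref{V0}, \eqref{diag} and \eqref{off} in \eqref{cauchy}. For $N$ large in terms of $\eps$ and $w$ we obtain
\[
\frac{|\Sigma|}{N\fs}\le\frac\eps2+O\Bigl(C\bigl((\log w)^{-1/24}+W^4\|f\|+N^{-1/200}\bigr)^{1/2}\Bigr).
\]
The implied constant is absolute, and $C$ depends only on $\eps$. We first choose $w$ large in terms of $\eps$, then $\delta$ small in terms of $\eps$ and $w$, and finally $N_0$. For $\|f\|\le\delta$ and $N\ge N_0$ the right side is then at most $\eps$. In view of \eqref{lower}, this proves \eqref{mt}.

\section{Derivation of the Independence Theorem}

We need the structure theorem of Frantzikinakis and Host \cite[Theorem 2.1]{FH}, in the case of the $U^3$ norm. Its uniformity in $f$ is important, since our functions may vary with $N$.

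\begin{lem}[Frantzikinakis--Host]\label{FHlem}
For every $\eta>0$ there are positive integers $Q$, $K$ such that the following holds for all sufficiently large $P$. Let $q$ be a prime with $10P<q\le20P$, and let $f$ be any $1$-bounded multiplicative function. Then, as functions on $\Z/q\Z$, we have $f\mathbf 1_{[1,P]}=f'+f''$, where $f'$ is $1$-bounded and
\[
|f'(n+Q)-f'(n)|\le K/q\quad\text{for all }n,\qquad\qquad\|f''\|_{U^3(\Z/q\Z)}\le\eta.
\]
\end{lem}

Let $f$ and $L$ be as in Theorem \ref{IT}, and put $f_0=(f-L)\mathbf 1_{[1,P]}$. We claim that
\begin{equation}\label{f0}
\|f_0\|=o(1).
\end{equation}
Fix $\eta>0$ and apply Lemma \ref{FHlem}. On $\Z/q\Z$ we have $f_0=G+f''$, where $G=f'-L\mathbf 1_{[1,P]}$. This function satisfies
\[
|G|\le2,\qquad\E_{n\,(q)}|G(n+Q)-G(n)|\le(K+2Q)/q.
\]
In the average which defines the eighth power of the norm of $f_0$, we replace seven of the eight copies of $f_0$ by $G$, one at a time. By the Gowers--Cauchy--Schwarz inequality \cite[Appendix B]{GT} each replacement costs $O(\eta)$. Thus
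\begin{equation}\label{dual}
\|f_0\|_{U^3(\Z/q\Z)}^8=\frac1q\sum_{1\le n\le P}f_0(n)\Delta(n)+O(\eta),
\end{equation}
where
\[
\Delta(n)=\E_{h\in(\Z/q\Z)^3}\ \prod_{\omega\ne0}\mathcal C^{|\omega|}G(n+\omega\cdot h).
\]
For every $\omega\ne0$ the point $n+\omega\cdot h$ is uniformly distributed modulo $q$. Hence $\Delta(n)\ll1$ and $\Delta(n+Q)-\Delta(n)\ll(K+Q)/q$ for all $n$. We split the sum in \eqref{dual} into classes modulo $Q$. Partial summation and \eqref{even} show that it is $o(P)$. Since $\eta$ is arbitrary and $q\asymp P$, this proves \eqref{f0}.

The function $f_0(n)+f_0(-n)$ is bounded by $2$, and its norm is $o(1)$ by the triangle inequality. It agrees with $f(|n|)-L$ for $0<|n|\le P$. The points of $\scal$ with a zero coordinate number at most
\begin{equation}\label{zero}
4\sum_{|n|\le P}r(N-n^2)\le N^{1/2+o(1)}.
\end{equation}
So Theorem \ref{IT} follows from the Main Theorem, applied to $\frac12(f_0(n)+f_0(-n))$ and to the restriction of $g$ to $[-P,P]$.

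\section{Derivation of the Smooth Squares and Parity Theorems}

Fix $0<\theta\le1$, put $y=N^{\theta/2}$, and let $f$ be the indicator of the positive integers $n$ with $P^+(n)\le y$. This function is multiplicative. By Dickman's theorem \cite[Chapter III.5]{Te},
\[
\sum_{n\le t}f(n)=\rho(1/\theta)\,t+o(P)\qquad\text{uniformly for }0\le t\le P.
\]
To pass to progressions we write $f(n)=\sum\mu(d)$, the sum being over the divisors $d$ of $n$ which have no prime factor up to $y$. If $Q$ is fixed and $N$ is large, all such $d$ are prime to $Q$. Each $d\le t$ therefore contributes $O(1)$ to
\[
\sum_{n\le t,\ n\equiv a\ (Q)}f(n)-\frac1Q\sum_{n\le t}f(n).
\]
Since $y\to\infty$, only $o(P)$ integers $d\le P$ are free of prime factors up to $y$. So \eqref{even} holds with $L=\rho(1/\theta)$.

The set $\scal$ is invariant under permutations of the coordinates. We may therefore apply Theorem \ref{IT} to the four coordinates in succession, replacing the condition on $x_j$ by the factor $\rho(1/\theta_j)$. The points with a zero coordinate are negligible by \eqref{zero}. As $\rho$ is positive, this proves Theorem \ref{SST}.

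If $8\nmid N$, Corollary \ref{cor} is immediate from \eqref{sst} and \eqref{zero}. In general write $N=4^kN'$ with $8\nmid N'$. If $N'\le N^\eps$ we take any representation of $N'$. If $N'>N^\eps$, then $N'$ is large and we take a representation supplied by the case just treated. Multiplying the coordinates by $2^k$ gives the required representation of $N$.

Finally, $f=\lambda$ satisfies \eqref{even} with $L=0$, by the prime number theorem for arithmetic progressions. Let $e_1,\dots,e_4\in\{\pm1\}$. Up to the error \eqref{zero}, the number of $x\in\scal$ with $\lambda(x_j)=e_j$ for all $j$ is
\[
\frac1{16}\sum_{x\in\scal}\ \prod_{j=1}^4\bigl(1+e_j\lambda(x_j)\bigr).
\]
On multiplying out we get $\frac1{16}|\scal|$ and fifteen further sums. Each of these contains some $\lambda(x_j)$ as a factor, so it is $o(|\scal|)$ by Theorem \ref{IT}. This proves Theorem \ref{PT}.

\begin{thebibliography}{xxxx}

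\bibitem[BBD]{BBD} V. Blomer, J. Br\"udern and R. Dietmann,
Sums of smooth squares,
{\it Compos. Math.} {\bf 145} (2009), 1401--1441.

\bibitem[BF]{BF} J. Br\"udern and \'E. Fouvry,
Lagrange's four squares theorem with almost prime variables,
{\it J. Reine Angew. Math.} {\bf 454} (1994), 59--96.

\bibitem[FH]{FH} N. Frantzikinakis and B. Host,
Higher order Fourier analysis of multiplicative functions and applications,
{\it J. Amer. Math. Soc.} {\bf 30} (2017), 67--157.

\bibitem[GP]{GP} B. Green and S. Peluse,
Sums of four squares of primes, arXiv:2612.18845.

\bibitem[GS]{GS} B. Green and M. Sawhney,
Primes of the form $p^2+nq^2$, arXiv:2410.04189.

\bibitem[GT]{GT} B. Green and T. Tao,
Linear equations in primes,
{\it Ann. of Math.} {\bf 171} (2010), 1753--1850.

\bibitem[HR]{HR} H. Halberstam and H.-E. Richert,
{\it Sieve Methods}, Academic Press (London), 1974.

\bibitem[Ma]{Ma} L. Matthiesen,
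Linear correlations amongst numbers represented by positive definite binary quadratic forms,
{\it Acta Arith.} {\bf 154} (2012), 235--306.

\bibitem[Pl]{Pl} V.A. Plaksin,
An asymptotic formula for the number of solutions of a nonlinear equation for prime numbers,
{\it Math. USSR Izv.} {\bf 18} (1982), 275--348.

\bibitem[Sh]{Sh} P. Shiu,
A Brun--Titchmarsh theorem for multiplicative functions,
{\it J. Reine Angew. Math.} {\bf 313} (1980), 161--170.

\bibitem[TZ]{TZ} T. Tao and T. Ziegler,
The primes contain arbitrarily long polynomial progressions,
{\it Acta Math.} {\bf 201} (2008), 213--305.

\bibitem[Te]{Te} G. Tenenbaum,
{\it Introduction to Analytic and Probabilistic Number Theory}, 3rd ed.,
Grad. Stud. Math. {\bf 163}, AMS (Providence), 2015.

\end{thebibliography}
\end{document}
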